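# Every Algorithm Is a Mechanism: Black-Box Reductions for the Price of Anarchy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lucier and Borodin asked whether a black-box approximation algorithm for welfare maximization can be converted into a mechanism that approximately preserves its ratio at every Bayes–Nash equilibrium. We show that it can, for every problem in which agents can be excluded. Any α-approximation algorithm yields a one-round, prior-free mechanism with price of anarchy α+ε that calls the algorithm at most once. Valuations may be multi-dimensional and arbitrarily correlated, and the algorithm need not be monotone.

This mechanism may pay the agents. If winners must instead pay their bids, we obtain 4α+ε, and some constant-factor loss is necessary. For monotone single-parameter algorithms we obtain 2α+ε with one real bid per agent. This lowers the price of anarchy of winner-pays-bid single-minded combinatorial auctions on m items from O(√m) to 2+ε.

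## 1. The question and previous work

Hartline, Johnsen, Nekipelov and Zoeter [HJNZ19] ask how to turn an allocation algorithm into a mechanism in which winners pay their bids. They note that the literature had not found good mechanisms of this kind for general environments. Their solution infers values from bids. It needs single-parameter agents, a monotone algorithm and many rounds. It reproduces the repeated truthful mechanism, including that mechanism's non-truthful equilibria.

The general question was posed by Lucier and Borodin [LB10]:

> Can a given black-box approximation algorithm be converted into a mechanism that approximately preserves its approximation ratio at every Bayes-Nash Equilibrium?

Dütting, Kesselheim and Tardos [DKT15] call a general reduction from mechanism design to algorithm design "the most sweeping positive result that one could hope for". The strongest earlier results that I know of are the following.

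- **Special algorithms.** The answer is yes for greedy algorithms [LB10]. It is also yes for oblivious rounding of a smooth relaxation, at the cost of the relaxation's own price of anarchy [DKT15]. For single-value bidders there is a general reduction that loses a factor logarithmic in the range of values [BLP09].
- **Winner-pays-bid mechanisms.** In single-minded combinatorial auctions, maximizing the sum of bids has price of anarchy m, while a greedy rule achieves O(√m) [LB10, HHT23]. The standard proof method, smoothness, cannot substantially improve on the greedy rule [DK15]. See [Har26] for a recent survey.
- **Known priors.** With independent values and samples from the prior, there are Bayesian incentive compatible reductions [HL10, DHKN17]. They guarantee one good equilibrium, and in high dimension such reductions need exponentially many queries [GLT19]. With samples of bids, there are near-optimal single-parameter winner-pays-bid mechanisms [HT19].
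- **Truthful mechanisms.** No general truthful reduction exists [CIL12]. For succinctly described submodular bidders, polynomial-time truthful mechanisms lose a polynomial factor unless NP ⊆ P/poly [DV12], although an e/(e−1)-approximation algorithm exists [Von08].
- **VCG-based mechanisms.** The second-chance mechanism [NR07] accepts any algorithm, but its welfare guarantee is conditional on truthful play.

## 2. Model and results

There are $n$ agents. Agent $i$ has a finite set $X_i$ of options, containing a null option $\bot$ and at least one other. The feasible allocations form a set $\mathcal F\subseteq\prod_iX_i$.

As in [LB10], agents can be **excluded**: replacing any coordinate of a feasible allocation by $\bot$ preserves feasibility. We delete options that occur in no feasible allocation. Each remaining option can then be given to its agent while all others receive $\bot$.

Agent $i$ has a private valuation $v_i:X_i\to\mathbb R_{\ge0}$ with $v_i(\bot)=0$, taken from an arbitrary class $V_i$. Her utility is expected value minus expected payment. An algorithm is a possibly randomized map $A:\prod_iV_i\to\mathcal F$. Write

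$$W(x;v)=\sum_iv_i(x_i),\qquad \mathrm{OPT}(v)=\max_{x\in\mathcal F}W(x;v),\qquad \mathrm{ALG}(v)=\mathbb E\,W(A(v);v).$$

The algorithm is an $\alpha$-approximation if $\mathrm{ALG}(v)\ge \mathrm{OPT}(v)/\alpha$ for all $v$.

A mechanism collects one sealed message $m_i$ from each agent and chooses an allocation and payments. Our mechanisms use no information about any prior. A mechanism is **pay-your-bid** if $m_i$ alone determines bids $b_i(x)\ge0$, with $b_i(\bot)=0$, and agent $i$ pays her bid on the option she receives.

An **equilibrium** is a joint distribution of $(v,m)$ with $\mathbb E\,\mathrm{OPT}(v)<\infty$ in which no agent gains in expectation by replacing $m_i$ with a function of $(v_i,m_i)$. All maps are assumed measurable. This notion includes mixed Bayes–Nash equilibria for every correlated prior and every structure of additional signals. It also includes correlated equilibria under complete information.

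Let $\mathrm{SW}$ be the expected welfare of the mechanism's allocation. The **price of anarchy** is the supremum of $\mathbb E\,\mathrm{OPT}(v)/\mathrm{SW}$ over all equilibria. Fix $\varepsilon\in(0,1)$.

**Theorem 1 (lossless reduction).** For every algorithm $A$ there is a mechanism in which every equilibrium satisfies
$$\mathrm{SW}\ \ge\ \mathbb E\,\mathrm{ALG}(v)-\varepsilon\,\mathbb E\,\mathrm{OPT}(v).$$
Agent $i$ submits $O\big(\varepsilon^{-2}\log^2(2/\varepsilon)\log(2n/\varepsilon)\big)$ valuations from $V_i$, and the mechanism calls $A$ at most once.

For an $\alpha$-approximation, using $\varepsilon/\alpha$ in place of $\varepsilon$ gives price of anarchy at most $\alpha/(1-\varepsilon)$.

**Theorem 2 (pay-your-bid reduction).** For every $\alpha$-approximation $A$ there is a pay-your-bid mechanism with price of anarchy at most $4\alpha/(1-\varepsilon)$ that calls $A$ at most once.

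- (a) For arbitrary classes $V_i$, a message is a pair of valuations from $V_i$.
- (b) If each $V_i$ is the class of all integer-valued valuations, a message can be just one real bid per option.

In a *single-parameter* problem, each agent is either served or not, and her value is any $v_i\ge0$. A deterministic algorithm is *monotone* if a served agent remains served when her value increases.

**Theorem 3 (one bid per agent).** For every monotone single-parameter $\alpha$-approximation there is a winner-pays-bid mechanism with price of anarchy at most $2\alpha/(1-\varepsilon)$. Each agent submits one real number, and her probability of winning is nondecreasing in it.

**Theorem 4 (pay-your-bid must lose a constant).** There is a correlated prior for one item and two bidders with the following property. In every pay-your-bid mechanism in which bidders can secure nonnegative utility, every Bayes–Nash equilibrium has $\mathrm{SW}\le\frac{24}{25}\mathbb E\,\mathrm{OPT}(v)$.

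Equilibria exist in Theorems 1 and 2(a) whenever the $V_i$ are finite, by Nash's theorem. This covers valuations of bounded description length. For Theorems 2(b) and 3, we prove existence for every finitely supported prior.

Apart from calling $A$, the mechanisms of Theorems 1 and 2(a) only draw random numbers, sample one option, and evaluate submitted valuations. They run in expected polynomial time whenever these operations and $A$ do.

Some consequences follow. The first two rows use exact winner determination.

| Setting | Earlier bound | New bound |
|---|---|---|
| Single-minded bidders with known bundles, winner-pays-bid | $O(\sqrt m)$ [LB10] | $2+\varepsilon$ |
| General combinatorial auctions, pay-your-bid | $O(\sqrt m)$ [LB10] | $4+\varepsilon$ |
| $d$-sparse packing programs, pay-your-bid, polynomial time | $O(d^2)$ [DKT15] | $O(d)$, from the same algorithm |
| Submodular bidders, polynomial time with value queries | $\frac e{e-1}$ for independent priors [ST13] | $\frac e{e-1}+\varepsilon$ for all priors |

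**Ideas and credit.** Using a revealed value in the allocation normally destroys the incentive to reveal it. This is the circularity discussed in [HJNZ19]. We avoid it by letting an agent's report enter the algorithm only in determining what *other* agents receive. An arbitrarily small incentive then makes the report exactly truthful.

That incentive is a Becker–DeGroot–Marschak lottery [BDM64]. Combining a rare lottery with many reports goes back to Abreu and Matsushima [AM92]. Theorem 1 uses Groves payments [Gro73], as in [NR07], and its shifting argument resembles the potential argument for global games [FMP03]. Deviating to half one's value is standard [ST13].

## 3. The lossless reduction

Groves payments make every agent want to maximize welfare. The agents may nevertheless coordinate on false inputs that no single agent can improve. Our mechanism makes a *joint* step toward the truth equal to an average of *unilateral* deviations.

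### A strictly truthful lottery

For $r\ge0$, let
$$H(r)=1-\frac1{(1+r)^2},\qquad P(r)=\frac{r^2}{(1+r)^2},\qquad \sigma(v,r)=vH(r)-P(r).$$
Suppose an option is sold with probability $H(r)$ at price $r/(2+r)$. The expected payment is $P(r)$, so a buyer with value $v$ gets utility $\sigma(v,r)$. We have $\partial_r\sigma=(v-r)H'(r)$, with $H'>0$, and $\sigma(v,0)=0$. Therefore
$$r=v\ \text{ uniquely maximizes }\ \sigma(v,r),\qquad\text{and}\qquad \sigma(v,v)\ge0.\tag{1}$$

### The mechanism

Set
$$\eta=\varepsilon/5,\quad L=\lceil\log_2(2/\eta)\rceil,\quad B=\lceil4L/\eta\rceil,\quad D=\lceil4B\ln(n/\eta)\rceil,$$
$$K=BD,\quad M=n(K+D),\quad\theta=L/M,\quad R=(1+\theta)^M.$$
Since $\theta\le1$, we have $1+\theta\ge2^\theta$, and hence $R\ge2^L\ge2/\eta$. Define a probability distribution on $\{0,\dots,M-1\}$ by
$$\pi(s)=\frac{\theta(1+\theta)^s}{R-1}.$$
Note that $\pi(s)\le2\theta$.

Agent $i$ submits $K$ **claims** $a_i^0,\dots,a_i^{K-1}\in V_i$ and one **report** $r_i\in V_i$. Put $a_i^t=r_i$ for all $t\ge K$.

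*With probability $\eta$, run an audit.* Choose an agent $i$ and an option $x\ne\bot$ from a fixed distribution with full support. Sell $x$ to $i$ by the lottery above, with $r=r_i(x)$. Everyone else receives and pays nothing.

*Otherwise, run the main branch.*

1. Draw $S\sim\pi$. Throw $S$ balls independently and uniformly into $n$ bins, and let $\ell_i$ be the load of bin $i$.
2. Compute $y=A(z(\ell))$, where $z(\ell)=(a_1^{\ell_1},\dots,a_n^{\ell_n})$.
3. If $\ell_i\ge K$, agent $i$ is a **ghost**: she receives $\bot$ and pays nothing.
4. If $\ell_i<K$, agent $i$ receives $y_i$ and pays $h_i-\sum_{j\ne i}r_j(y_j)$.

Here $h_i$ is any quantity that does not depend on $i$'s message. It cancels from every comparison below. Taking $h_i=0$ gives a single-call mechanism in which an agent who reports truthfully never has negative utility. Section 7 discusses other choices.

**Lemma 5.** In the main branch, there is a ghost with probability at most $2\eta$. If exactly $M$ balls are thrown, all loads are at least $K$ with probability at least $1-\eta$.

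*Proof.* First,
$$\Pr[S>n(K-D)]\le2nD\cdot2\theta=\frac{4DL}{K+D}\le\frac{4L}B\le\eta.$$
Given any value $S\le n(K-D)$, each load is binomial with mean at most $K-D$. By Bernstein's inequality, it reaches $K$ with probability at most $e^{-D^2/(2K)}$.

With $M$ balls, each load has mean $K+D\le2K$. By Chernoff's bound, it is below $K$ with probability at most $e^{-D^2/(4K)}$.

Both probabilities are at most $e^{-D/(4B)}\le\eta/n$. Union bounds over the bins give the two statements. ∎

### Proof of Theorem 1

Fix an equilibrium, and write $O=\mathbb E\,\mathrm{OPT}(v)$.

**Step 1: reports are truthful.** Agent $i$'s utility in the main branch does not depend on $r_i$. If she is a ghost, her utility is zero. Otherwise $r_i$ enters neither the algorithm's input nor her payment.

By (1) and full support, her audit utility is uniquely maximized by $r_i=v_i$. So a message with $r_i\ne v_i$ is strictly dominated by the message with the same claims and the true report. Hence $r=v$ almost surely.

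**Step 2: the shift deviation.** For a fixed load vector $\ell$, define
$$f(\ell)=\mathbb E\,W(A(z(\ell));v)\in[0,O].$$
The expectation is over the equilibrium and the coins of $A$. This quantity counts the options assigned to ghosts before they are excluded. By Step 1, agent $i$'s expected utility given $\ell$ is $f(\ell)-\mathbb E[h_i\mid\ell]$ if $\ell_i<K$, and zero otherwise.

Let agent $i$ keep her report, delete her first claim, and append her report as a new last claim:
$$(a_i^0,a_i^1,\dots,a_i^{K-1};\,r_i)\ \longmapsto\ (a_i^1,\dots,a_i^{K-1},r_i;\,r_i).$$
Her audit utility is unchanged. The input at load vector $\ell$ becomes $z(\ell+e_i)$, where $e_i$ is the $i$th unit vector. Her expected gain is therefore
$$(1-\eta)\,\mathbb E_\ell\Big[\mathbf 1\{\ell_i<K\}\big(f(\ell+e_i)-f(\ell)\big)\Big].$$
If $\ell_i\ge K$, then $z(\ell+e_i)=z(\ell)$, so the indicator can be dropped. The equilibrium condition gives
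$$\mathbb E_\ell\big[f(\ell+e_i)-f(\ell)\big]\le0\qquad\text{for every }i.\tag{2}$$

Let $\varphi(s)$ be the expectation of $f(\ell)$ when exactly $s$ balls are thrown. Adding $e_i$ for a uniformly random $i$ is the same as throwing one more ball. Averaging (2) over $i$ gives
$$\sum_{s=0}^{M-1}\pi(s)\big(\varphi(s+1)-\varphi(s)\big)\le0.\tag{3}$$

**Step 3: telescoping.** Let $\Phi=\sum_s\pi(s)\varphi(s)=\mathbb E_\ell f(\ell)$. Shifting the index of summation gives
$$\sum_{s=0}^{M-1}(1+\theta)^{s+1}\varphi(s+1)=\sum_{s=0}^{M-1}(1+\theta)^s\varphi(s)+R\varphi(M)-\varphi(0).$$
So the left side of (3) equals
$$\frac{\theta}{1+\theta}\left(\frac{R\varphi(M)-\varphi(0)}{R-1}-\Phi\right).\tag{4}$$
Since $1/(R-1)\le\eta$, it follows that
$$\Phi\ge\frac{R\varphi(M)-\varphi(0)}{R-1}\ge\varphi(M)-\eta O.$$
When all loads are at least $K$, the algorithm's input is $r=v$. Lemma 5 therefore gives $\varphi(M)\ge(1-\eta)\,\mathbb E\,\mathrm{ALG}(v)$. Thus
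$$\Phi\ge\mathbb E\,\mathrm{ALG}(v)-2\eta O.$$

**Step 4: realized welfare.** The loads are independent of $(v,m)$. By Lemma 5, excluding the ghosts costs at most $2\eta O$. Running the audit in place of the main branch costs at most $\eta O$. Hence
$$\mathrm{SW}\ge\Phi-3\eta O\ge\mathbb E\,\mathrm{ALG}(v)-5\eta O.$$
Since $5\eta=\varepsilon$ and $K=O(B^2\log(n/\eta))$, the theorem follows. ∎

## 4. Pay-your-bid mechanisms

Let $\eta=\varepsilon/2$. In both parts of Theorem 2, agent $i$'s message determines one claim $a_i\in V_i$ and a report $r_i\in V_i$. The mechanism first **nominates** agents for options.

- With probability $\eta$, it nominates a single agent for a single non-null option, drawn from a fixed distribution with full support.
- Otherwise, independent fair coins make each agent *active* or a *ghost*. Set $z_i=a_i$ for active agents and $z_i=r_i$ for ghosts. Each active agent $i$ is nominated for $A_i(z)$.

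An agent nominated for $x$ receives $x$, and pays $b_i(x)$, with a probability that depends only on $x$ and her own message. In every other case she receives $\bot$ and pays nothing.

An agent's probability of being nominated for any given non-null option is positive. It depends on her own message only through her claim.

**Lemma 6.** Suppose that in an equilibrium, for every $i$ and almost surely:

1. $a_i+r_i\ge v_i$ pointwise.
2. When nominated for $x$, agent $i$ pays at least $(1-\eta)a_i(x)/2$ in expectation.
3. Agent $i$ has a deviation whose claim is $r_i$, under which a nomination for any $x$ gives her utility at least $(1-\eta)r_i(x)/2$.

Then $\mathrm{SW}\ge(1-\eta)^2\,\mathbb E\,\mathrm{OPT}(v)/(4\alpha)$.

*Proof.* Put
$$C_i=\mathbb E\,a_i\big(A_i(a_i,z_{-i})\big),\qquad G_i=\mathbb E\,r_i\big(A_i(r_i,z_{-i})\big).$$
Let $x^*$ be an optimal allocation for $v$. The coins are independent of $(v,m)$, so
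$$\frac12\sum_i(C_i+G_i)=\mathbb E\,W(A(z);z)\ge\frac1\alpha\,\mathbb E\,W(x^*;z)=\frac1{2\alpha}\,\mathbb E\sum_i(a_i+r_i)(x_i^*).$$
By condition 1, $\sum_i(C_i+G_i)\ge\mathbb E\,\mathrm{OPT}(v)/\alpha$.

With probability $(1-\eta)/2$, the algorithm is run and agent $i$ is active. By condition 2, her expected payment is at least $(1-\eta)^2C_i/4$.

The deviation in condition 3 earns her at least $(1-\eta)^2G_i/4$, so her equilibrium utility is at least this much. Welfare is the sum of all payments and utilities, which proves the lemma. ∎

### Proof of Theorem 2(a)

The message is the pair $(a_i,r_i)$. A nominee for $x$ receives it with probability
$$\gamma_i(x)=1-\eta+\eta H(r_i(x)).$$
Her bid is
$$b_i(x)=\frac{(1-\eta)\,a_i(x)/2+\eta P(r_i(x))}{\gamma_i(x)}.$$
Condition 2 is immediate. Her utility from a nomination for $x$ is
$$(1-\eta)\big(v_i(x)-a_i(x)/2\big)+\eta\,\sigma\big(v_i(x),r_i(x)\big).$$

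Her nomination probabilities are positive and do not depend on $r_i$. By (1), any message with $r_i\ne v_i$ is strictly dominated. Thus $r_i=v_i$ almost surely, which gives condition 1. The deviation $(v_i,v_i)$ satisfies condition 3, again by (1). Lemma 6 now applies, and $(1-\eta)^2\ge1-\varepsilon$. ∎

## 5. Reading the value from the bid

We now remove the separate report. As [HJNZ19] use, a bidder who wins with probability $g(b)$ and bids optimally has value $b+g(b)/g'(b)$. We divide the possible bids into cells. Within a cell, competition will only multiply $g$ by a constant, so this formula holds whatever the bidder believes about her opponents.

Let $(c_k)$ be a strictly increasing nonnegative sequence indexed by $\mathbb Z$ or $\mathbb Z_{\ge0}$. Call the intervals $[c_k,c_{k+1})$ **cells**. Put $w_k=\eta/(4(1+k^2))$, so that $\sum_kw_k<\eta$. For $b=c_k+t(c_{k+1}-c_k)$ with $t\in[0,1)$, define
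$$g(b)=\exp\Big(-\eta+\sum_{j<k}w_j+w_k(2\sqrt t-t)\Big),\qquad \rho(b)=b+\frac{(c_{k+1}-c_k)\sqrt t}{w_k(1-\sqrt t)}.$$
The function $g$ is continuous and increasing, with values in $[1-\eta,1]$.

**Lemma 7.** For every $v\ge0$, the function $(v-b)g(b)$ has a unique maximizer in each cell $[c_k,c_{k+1})$. If $v\le c_k$, the maximizer is $c_k$. If $v>c_k$, it satisfies $c_k<b<v$ and $\rho(b)=v$.

*Proof.* In the interior of the cell,
$$\frac{g'(b)}{g(b)}=\frac{w_k(1-\sqrt t)}{(c_{k+1}-c_k)\sqrt t}>0.$$
Hence $\rho(b)=b+g(b)/g'(b)>b$, and the derivative of $(v-b)g(b)$ is $g'(b)(v-\rho(b))$. Across the cell, $\rho$ increases continuously and strictly from $c_k$ to $\infty$. The lemma follows. ∎

### Proof of Theorem 2(b)

Take $\eta=\varepsilon/2$ and $c_k=k/2$ for $k\ge0$. Agent $i$ submits a real bid $b_i(x)\ge0$ for each $x\ne\bot$. Decode these bids as
$$a_i(x)=\lfloor2b_i(x)\rfloor,\qquad r_i(x)=\begin{cases}0&\text{if }2b_i(x)\text{ is an integer},\\ \lfloor\rho(b_i(x))\rfloor&\text{otherwise.}\end{cases}$$
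Nominate as in Section 4. A nominee for $x$ receives it with probability $g(b_i(x))$.

Moving bids within their cells leaves the agent's nomination probabilities unchanged, and these are positive. So in equilibrium each $b_i(x)$ is almost surely the maximizer given by Lemma 7.

Consequently, either $r_i(x)=v_i(x)$, or else $r_i(x)=0$ and $a_i(x)\ge2v_i(x)$. In both cases,
$$r_i(x)\le v_i(x)\le a_i(x)+r_i(x).$$
This gives condition 1 of Lemma 6. Condition 2 holds because $b_i\ge a_i/2$ and $g\ge1-\eta$. The deviation to the bids $r_i/2$ has claim $r_i$, and it satisfies condition 3 because $r_i\le v_i$. Lemma 6 gives the bound.

For existence, fix a valuation. A sufficiently large bid on any option makes total utility negative, because nomination probabilities are bounded below. Bidding zero on everything gives nonnegative utility. So only finitely many choices of cells matter, and each has one best bid vector. For a finitely supported prior, Nash's theorem applied to these vectors gives an equilibrium of the full game. ∎

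### Proof of Theorem 3

Take $\eta=\varepsilon/3$ and $c_k=(1+\eta)^k$ for $k\in\mathbb Z$. Regard the output of $A$ as the set of served agents.

For a bid $b_i\in[c_k,c_{k+1})$, put
$$a_i=2c_k,\qquad z_i=\max\{a_i,\rho(b_i)\}.$$
For $b_i=0$, put $a_i=z_i=0$ and $g(0)=0$.

**The mechanism.** With probability $\eta$, nominate one uniformly random agent. Otherwise, nominate every agent $i$ for which $i\in A(a_i,z_{-i})$. Each nominee is served with probability $g(b_i)$, and pays $b_i$ if served.

Since $a_i\le z_i$ and $A$ is monotone, all nominees in the second branch belong to $A(z)$. The outcome is therefore feasible. Agent $i$ is served with probability
$$x_i(b)=g(b_i)\Big(\frac\eta n+(1-\eta)\,\mathbf 1\{i\in A(a_i,z_{-i})\}\Big).$$
This is nondecreasing in $b_i$. The second factor is positive, and it is constant as $b_i$ ranges over a cell.

**Equilibrium bids reveal values.** If $v_i=0$, all positive bids are strictly dominated by $0$. If $v_i>0$, the bid $0$ and all bids $b_i\ge v_i$ are strictly dominated by $v_i/2$. By Lemma 7, any other bid with $\rho(b_i)\ne v_i$ is strictly dominated within its cell. Hence, almost surely,
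$$b_i\le v_i\qquad\text{and}\qquad z_i=\max\{a_i,v_i\}.$$

**Welfare.** Put $\kappa=(1-\eta)^3/2$. We claim that
$$\mathbb E[v_ix_i(b)]\ge\kappa\,\mathbb E\big[z_i\,\mathbf 1\{i\in A(z)\}\big].\tag{5}$$

On the event $a_i\ge v_i$, we have $z_i=a_i\le2b_i\le2v_i$. If $z_i>0$ and $i\in A(z)$, then $x_i(b)\ge(1-\eta)^2$. So on this event the inequality holds pointwise.

On the event $a_i<v_i$, we have $z_i=v_i$. This event is determined by $(v_i,b_i)$, so the agent can deviate on exactly this event. Let her bid the smallest grid point $c\ge v_i/2$. Then $v_i-c\ge(1-\eta)v_i/2$, and her new claim is $2c\ge z_i$.

By monotonicity, she is now nominated in the second branch whenever $i\in A(z)$. The deviation therefore gives her utility at least $\kappa z_i\mathbf 1\{i\in A(z)\}$. Her expected equilibrium utility on this event is at least the expectation of that quantity, and her value received is at least her utility. This proves (5).

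Summing (5) over $i$ and using $z\ge v$ gives
$$\mathrm{SW}\ge\kappa\,\mathbb E\,W(A(z);z)\ge\frac\kappa\alpha\,\mathbb E\,\mathrm{OPT}(z)\ge\frac{1-\varepsilon}{2\alpha}\,\mathbb E\,\mathrm{OPT}(v).$$

**Existence.** Fix a value $v>0$, and let $U(b)=(v-b)g(b)$. As $b\downarrow0$, $U(b)$ tends to $ve^{-\eta}$. As $k\to-\infty$, $c_k$ decays exponentially while $w_{k-1}$ decays polynomially. So for some $k$ with $c_k<v$,
$$U(c_k)\ge ve^{-\eta}(1-c_k/v)(1+w_{k-1})>ve^{-\eta}.$$
The nomination probability is positive and nondecreasing in the bid, so $c_k$ dominates all sufficiently small bids. The remaining bids below $v$ meet finitely many cells, each with one best bid. Nash's theorem now gives an equilibrium for every finitely supported prior. ∎

Exact optimization with a fixed tie-breaking order is monotone. Thus **every downward-closed single-parameter environment has a winner-pays-bid mechanism with price of anarchy arbitrarily close to 2 or better.**

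## 6. Proof of Theorem 4

Let the value profiles
$$(0.1,\,0),\qquad(6,\,0),\qquad(6,\,4),\qquad(3,\,4)$$
have probabilities proportional to $60,3,1,4$. We compute with these unnormalized weights. The optimal welfare is $6+18+6+16=46$.

Fix a Bayes–Nash equilibrium in which each bidder observes only her own value. Let $p,q,t$ be the probabilities that bidder 1 wins in the first, third and fourth profiles. The welfare loss is at least
$$6(1-p)+2(1-q)+4t.\tag{6}$$

For a message $\mu$ of bidder 1, let $b(\mu)$ be its bid. Let $x(\mu)$ and $y(\mu)$ be its probabilities of winning when bidder 2 has value $0$ and $4$, respectively. Type 6 gets weighted utility $(6-b(\mu))(3x(\mu)+y(\mu))$ from this message.

Type 6 can secure at least $17.7p$. If $p=0$, this is the participation assumption. If $p>0$, type $0.1$ has a best response with $x(\mu)\ge p$. Its bid is at most $0.1$, since her utility is nonnegative. Type 6 can copy it.

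Since $3x(\mu)+y(\mu)\le4$, every best response of type 6 with $y(\mu)>0$ satisfies $6-b(\mu)\ge4.425p$. Such a message has
$$3-b(\mu)\ge1.5-4.5(1-p)-0.075.$$

Type 3 knows that bidder 2 has value 4, and her equilibrium utility is at most $3t$. She can copy the strategy of type 6, so
$$3t\ge q\big(1.5-4.5(1-p)-0.075\big)\ge1.5q-4.5(1-p)-0.075.$$
Thus $4t\ge2q-6(1-p)-0.1$. By (6), the loss is at least $1.9$, which exceeds $46/25$. ∎

## 7. Scope and open questions

**Little rationality is needed.** Each upper bound uses only two facts. Agents avoid strictly dominated messages, and each agent does not gain from one explicit deviation. Nobody has to optimize against the algorithm. In Theorem 1, submitting the true valuation in every position meets both requirements.

The second fact may hold approximately. Suppose the gains from the explicit deviations sum to at most $\delta$. The bounds in Theorems 2 and 3 then decrease by at most $\delta$. In Theorem 1, the right side of (3) becomes $\delta/((1-\eta)n)$. By (4), the welfare bound decreases by at most $(1+\theta)\delta/(\theta n)\le K\delta$.

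**The strict incentives are small.** With exponentially many options, they can be exponentially small. Unlike smoothness bounds, our theorems make no claim about general coarse correlated equilibria, or about approximate equilibria that use dominated messages.

**Theorem 1 may need subsidies.** With $h_i=0$, the mechanism pays the agents. If $V_i$ contains the zero valuation, one can instead use Clarke's formula $h_i=\sum_{j\ne i}r_j(A_j(0,z_{-i}))$, at the cost of $n$ more calls. An agent can then secure nonnegative expected utility by reporting truthfully and making every claim zero. Payments can still be negative.

Theorem 2 has both voluntary participation and nonnegative payments, and it loses a factor of four. Whether a lossless reduction can have both properties remains open. By Theorem 4, such a reduction cannot be pay-your-bid. The optimal constants in Theorems 2 and 3 are also open.
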